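\documentclass[11pt,reqno]{amsproc}

\usepackage[margin=1.0in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rmd}{{\rm d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\title{The sharp H\"older threshold for steady laminar flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Smooth steady Euler flows without islands on a periodic channel are known to be parallel. We ask how much regularity this requires, and find the critical H\"older exponent $\alpha_*=7-4\sqrt3\approx0.0718$. If $\alpha>\alpha_*$, a $C^\alpha$ weak steady state without islands is parallel on the channel and locally circular on the annulus, provided that its stagnation pressures form a null set. The proviso is automatic for Lipschitz flows and for flows without stagnation points, and on the channel it is unnecessary when $\alpha>1/2$. Conversely, every smooth non-stagnant parallel or circular flow is a limit in $C^{\alpha_*}$ of laminar, non-stagnant weak steady states that lack this symmetry. The same exponent is the exact threshold for Bernoulli's law away from stagnation points.
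\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be the periodic channel $\T\times[y_0,y_1]$, with $\T=\R/2\pi\mathbb Z$, or the annulus $\{r_0\le|z|\le r_1\}$, with $z=x+iy$. We call the components of $\partial M$ the walls. The velocity and pressure of a steady ideal fluid in $M$ obey
\begin{equation}\label{euler}
\begin{aligned}
\nabla\cdot(u\otimes u)+\nabla p&=0 &&\text{in } M,\\
\nabla\cdot u&=0 &&\text{in } M,\\
u\cdot\hat n&=0 &&\text{on }\partial M.
\end{aligned}
\end{equation}
For $0<\alpha<1$, a \emph{$C^\alpha$ steady state} is a pair $(u,p)\in C^\alpha(M)$ that satisfies the boundary condition and solves the equations in the sense of distributions in the interior. (On the regularity of the pressure, see \cite{BT}.) Then $u=\nabla^\perp\psi=(-\psi_y,\psi_x)$ for a streamfunction $\psi\in C^{1,\alpha}(M)$ that is constant on each wall. The flow is a \emph{shear flow} if $\psi=\psi(y)$, and \emph{circular} if $\psi=\psi(|z|)$. An \emph{island} is a connected component of some set $\{\psi>c\}$ or $\{\psi<c\}$ that contains no non-contractible loop. We write
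\[
Z=\{u=0\},\qquad U=M\setminus Z,
\]
and we shall use the following Sard-type condition:
\begin{equation}\label{P}\tag{P}
\text{the set $p(Z)$ of stagnation pressures has Lebesgue measure zero.}
\end{equation}
Our first result is that very little regularity is needed for the absence of islands to force symmetry.

\begin{theorem}\label{thm:rigid}
Let $\alpha>\alpha_*:=7-4\sqrt3$, and let $(u,p)$ be a $C^\alpha$ steady state without islands that satisfies \eqref{P}.
\begin{enumerate}
\item[(a)] On the channel, $u$ is a shear flow.
\item[(b)] On the annulus, $u$ is locally circular: each component of $U$ is a circular annulus surrounding the hole of $M$, on which $u$ is circular about the center of that annulus. If $Z$ has zero area, then $u$ is circular.
\end{enumerate}
Condition \eqref{P} holds whenever $u$ is Lipschitz. In {\rm(a)} it can be omitted if $\alpha>1/2$.
\end{theorem}

For $C^2$ flows without stagnation points, symmetry was proved by Hamel and Nadirashvili \cite{HN17,HN23}; see also \cite{WZ}. Drivas and Nualart \cite[Theorem 1.1]{DN} allowed stagnation points in $C^2$ flows that are \emph{laminar}, meaning that every component of a level set of $\psi$ is a non-contractible loop. Gui, Xie and Xu \cite{GXX26} then showed that a $C^1$ flow on the channel with no contractible closed streamline is a shear flow. Each of these hypotheses excludes islands: an island contains a whole level component on which $\psi$ is extremal and, if $u\in C^1$, a regular closed streamline by Sard's theorem. So, on the channel, Theorem \ref{thm:rigid} lowers the regularity in these results to $C^{1/2+}$ with no further assumption, and to $C^{\alpha_*+}$ under \eqref{P}.

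On the annulus the word ``locally'' is necessary. An example with open stagnant regions is given in \cite{GXX26}. Remark \ref{rem:cantor} gives a smooth laminar one, so the annular statement of \cite{DN} must also be read locally. Among other recent results, Gui, Li, Xie and Xu \cite{GLXX} prove pressure estimates and rigidity theorems for $H^1_{\rm loc}$ solutions, Cao, Fan and Zhan \cite{CFZ} treat flows without reversal that are $C^1$ in the interior of a rectangle, and Tione \cite{Tione} treats $L^3_{\rm loc}$ flows whose pressure is assumed constant.

The exponent in Theorem \ref{thm:rigid} cannot be lowered. Rigidity fails already at the endpoint.

\begin{theorem}\label{thm:flex}
Let $u_*$ be a smooth shear flow on the channel, or circular flow on the annulus, with no stagnation points. For every $\ve>0$ there is a $C^{\alpha_*}$ steady state with $\|u-u_*\|_{C^{\alpha_*}(M)}<\ve$ that is laminar and has no stagnation points, but is not a shear or circular flow.
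\end{theorem}

Bounded wild steady states in the plane were constructed by Choffrut and Sz\'ekelyhidi \cite{CS}, and H\"older continuous ones in three dimensions by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}. We know of no earlier continuous examples in two dimensions. A flow without stagnation points has no islands and satisfies \eqref{P}, so the two theorems give a complete answer in the setting of Hamel and Nadirashvili.

\begin{cor}
All $C^\alpha$ steady states without stagnation points on the channel (respectively, the annulus) are shear (respectively, circular) flows if and only if $\alpha>7-4\sqrt3$.
\end{cor}

What changes at $\alpha_*$ is the validity of Bernoulli's law, that is, of the local conservation of energy.

\begin{theorem}\label{thm:bern}
Let $(u,p)$ be a $C^\alpha$ weak solution of the steady Euler equations in a planar open set, with $\alpha>\alpha_*$. Near any point where $u\ne0$, the function $B=p+\frac12|u|^2$ is constant along streamlines. Moreover, writing $u=|u|(\cos\theta,\sin\theta)$, the functions $p$ and $\theta$ are $C^{1,\alpha}$ there, and
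\begin{equation}\label{CR}
\nabla^\perp p=|u|^2\nabla\theta .
\end{equation}
\end{theorem}

The flows of Theorem \ref{thm:flex} violate Bernoulli's law (Remark \ref{rem:bern}). Thus $\alpha_*$ plays for non-stagnant steady planar flows the role that Onsager's exponent $1/3$ plays for time-dependent ones \cite{CET,Isett,GR}.

Here is a heuristic explanation of the number $\alpha_*$. Suppose that $u$ is built from oscillations of frequency $\lambda_q$ and amplitude $\lambda_q^{-\alpha}$. The only oscillations that the steady equations admit at no cost are changes of speed across streamlines. If their amplitude varies along streamlines at frequency $\lambda_{q-1}$, they leave an unbalanced shear stress of size $\sigma=\lambda_q^{-\alpha}\lambda_{q-1}/\lambda_q$. An oblique wave of amplitude $\sigma^{1/2}$ can balance it. That wave does not solve the linearized equations, and has to be sustained by a streamwise normal stress of size $\sigma^{1/2}$. The next generation of speed oscillations supplies this stress if its amplitude is at least $\sigma^{1/4}$. With $\lambda_{q+1}=\lambda_q^b$ the requirement is
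\[
4\alpha b^2-(1+\alpha)b+1\le0,
\]
and some $b>1$ satisfies it exactly when $\alpha\le\alpha_*$.

The paper is organized as follows. Section \ref{sec:bern} proves Theorem \ref{thm:bern} by a bootstrap in streamline coordinates. One step is the dyadic subdivision argument from Young integration \cite{Young}. That streamlines can be smoother than the velocity is known for classical solutions \cite{Nad}.

Sections \ref{sec:channel} and \ref{sec:annulus} deduce symmetry from \eqref{CR} by following the flow angle along isobars. For smooth flows \eqref{CR} is just the momentum equation, and its consequence $\nabla\cdot(|u|^2\nabla\theta)=0$ underlies \cite{HN19,GXX24,GXX26}. On the annulus we play an isoperimetric inequality against Pohozaev's identity. This idea is due to Lions \cite{Lions}; we apply it to the level sets of $p$ instead of $\psi$. Section \ref{sec:stagnation} proves the last two assertions of Theorem \ref{thm:rigid}.

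Section \ref{sec:flex} proves Theorem \ref{thm:flex}. The scheme is in the tradition of Nash \cite{Nash} and De Lellis--Sz\'ekelyhidi \cite{DLS}, and includes an inner iteration at fixed frequency as in K\"all\'en \cite{Kallen}.

\section{Key properties of rough streamlines: Proof of Theorem \ref{thm:bern}}\label{sec:bern}

\subsection{Streamline coordinates}
Fix a point where $u\neq0$. After a rigid motion, a rescaling of $(u,p)$ and the addition of constants, it is the origin, and there $u=(1,0)$ and $p=\psi=0$. Put $s=-\psi$. Then $(x,s)$ are $C^{1,\alpha}$ local coordinates, and $y=h(x,s)$ with
\[
m:=h_x=u_2/u_1,\qquad \tau:=h_s=1/u_1 .
\]
In this section derivatives refer to $(x,s)$. The momentum equation says that the continuous forms $u_2\,\rmd s-p\,\rmd x$ and $u_1\,\rmd s+p\,\rmd y$ have $C^1$ primitives. Hence
\begin{equation}\label{laws}
\partial_x\tau=\partial_sm,\qquad \partial_xu_2=-\partial_sp,\qquad \partial_x(u_1+p\tau)=\partial_s(pm),
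\end{equation}
both in distributions and in integral form on each rectangle. We take $B$ and $w=(m,p)$ as the basic unknowns. They are $C^\alpha$, and
\begin{equation}\label{state}
|u|=\sqrt{2(B-p)},\qquad u_1=\frac1\tau=\frac{|u|}{\sqrt{1+m^2}},\qquad u_2=mu_1 .
\end{equation}
We work on squares centered at the origin, of side at most $1$, on which $|B-\frac12|$, $|m|$ and $|p|$ are at most $\frac1{10}$.

For an interval $I$, let $\av g_I(x)$ be the average of $g(x,s)$ over $s\in I$. For $f\in C^2([\frac25,\frac35])$ set
\[
V_f(x,I)=\av{f(B)}_I(x)-f\big(\av B_I(x)\big).
\]
This measures the fluctuation of $B$ across a stream tube. Given $x$ and $x'$, we abbreviate $\delta g=g(x')-g(x)$.

\begin{defi}
For $0<\gamma<1$, property $(H_\gamma)$ holds if there are a square $\mathcal Q$ centered at the origin and a constant $C$ such that $w\in C^\gamma(\mathcal Q)$ and, for all $f$ and $r\le1$,
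\[
|\delta V_f(\cdot,I)|\le C\|f\|_{C^2}\,r^\gamma
\quad\text{whenever }\{x,x'\}\times I\subset\mathcal Q,\ \ |I|\le r,\ \ |x-x'|\le r .
\]
\end{defi}

Clearly $(H_\alpha)$ holds, and $(H_\gamma)$ implies the same property for all smaller exponents.

\subsection{A self-improving estimate}

We first bound the drift of $B$ along a stream tube. For $|\varpi|\le\frac1{10}$ let $f_\varpi(B)=\sqrt{2(B-\varpi)}$.

\begin{lemma}\label{lem:drift}
Assume $(H_\gamma)$ with $\gamma\ne\frac12$. If $|I|=\ell\le r$ and $|x-x'|\le r$, then within $\mathcal Q$
\[
|\delta\av B_I|\le C\big(r\ell^{2\gamma-1}+r^{2\gamma}\big)+C\sup_\varpi|\delta V_{f_\varpi}(\cdot,I)| .
\]
\end{lemma}

\begin{proof}
Fix $s_0\in I$, write $p(x)=p(x,s_0)$, and define
\[
F(x,\varpi)=\av{f_\varpi(B)}_I(x),\quad
\mathcal A(x,x')=F(x',p(x))-F(x,p(x)),\quad
a(\rho)=\sup_{|x-x'|\le\rho}|\mathcal A(x,x')| .
\]
Since $F=f_\varpi(\av B_I)+V_{f_\varpi}$ and $f_\varpi'$ is bounded below by a positive constant,
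\begin{equation}\label{BA}
|\delta\av B_I|\le C|\mathcal A(x,x')|+C\sup_\varpi|\delta V_{f_\varpi}(\cdot,I)| .
\end{equation}
It is therefore enough to show that $a(r)\le C(r\ell^{2\gamma-1}+r^{2\gamma})$.

Suppose first that $|x-x'|\le\ell$, and let $w_0=(m_0,p_0)=w(x,s_0)$. A linear combination of the laws \eqref{laws} gives
\begin{equation}\label{quad}
\partial_xD=\partial_s\big((p-p_0)(m-m_0)\big),\qquad D:=u_1+m_0u_2+(p-p_0)\tau .
\end{equation}
By \eqref{state},
\[
D=\sqrt{2(B-p)}\,\frac{1+mm_0}{\sqrt{1+m^2}}+(p-p_0)\frac{\sqrt{1+m^2}}{\sqrt{2(B-p)}} .
\]
For each fixed $B$, the derivatives of this expression in $m$ and in $p$ vanish at $w=w_0$. So
$D=\sqrt{1+m_0^2}\,f_{p_0}(B)+O(|w-w_0|^2)$. On the rectangle $[x,x']\times I$ we have $|w-w_0|\le C\ell^\gamma$. Integrating \eqref{quad} over it yields $a(\ell)\le C\ell^{2\gamma}$.

Now let $\ell\le\rho\le1$ and $|x-x''|\le2\rho$, and let $x'$ be the midpoint. Then
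\[
\mathcal A(x,x'')-\mathcal A(x,x')-\mathcal A(x',x'')
=\int_{p(x')}^{p(x)}\big(\partial_\varpi F(x'',\varpi)-\partial_\varpi F(x',\varpi)\big)\,\rmd\varpi .
\]
Here $\partial_\varpi F=g(\av B_I)+V_g$ with $g=-1/f_\varpi$. By \eqref{BA} and $(H_\gamma)$, the integrand is bounded by $C(a(\rho)+\rho^\gamma)$, and the interval of integration has length at most $C\rho^\gamma$. Therefore
\[
\frac{a(2\rho)}{2\rho}\le(1+C\rho^\gamma)\frac{a(\rho)}\rho+C\rho^{2\gamma-1}.
\]
Iterate along $\rho_k=2^k\ell$ until $\rho_k\ge r$. The product of the factors $1+C\rho_j^\gamma$ is bounded, so
$a(\rho_k)/\rho_k\le C\sum_{j\le k}\rho_j^{2\gamma-1}\le C(\ell^{2\gamma-1}+\rho_k^{2\gamma-1})$, as required.
\end{proof}

\begin{lemma}\label{lem:boot}
Assume $(H_\gamma)$ with $\alpha\le\gamma<\frac{1-\alpha}2$. Then $(H_\beta)$ holds for every positive
\[
\beta<\gamma':=\min\Big\{\gamma+\alpha,\ \frac{2\alpha}{1+\alpha-2\gamma}\Big\}.
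\]
\end{lemma}

\begin{proof}
\emph{Step 1: the fluctuation.} Let $|I|\le r$ and $|x-x'|\le r$. Let $\mathcal I_k$ be the partition of $I$ into $2^k$ equal intervals, and let $J_\pm$ be the halves of an interval $J$. Telescoping,
\[
V_f(x,I)=\sum_{k\ge0}2^{-k}\sum_{J\in\mathcal I_k}E\big(\av B_{J_-},\av B_{J_+}\big),\qquad
E(a,b)=\frac{f(a)+f(b)}2-f\Big(\frac{a+b}2\Big).
\]
Normalize $\|f\|_{C^2}=1$. If $|J|=\ell$, the arguments of $E$ lie in the convex set $\{|a-b|\le C\ell^\alpha\}$, where $|E|\le C\ell^{2\alpha}$ and $|\nabla E|\le C\ell^\alpha$. Lemma \ref{lem:drift} and $(H_\gamma)$ give $|\delta\av B_{J_\pm}|\le C(r\ell^{2\gamma-1}+r^\gamma)$. Summing over $\ell=2^{-k}|I|$,
\begin{equation}\label{Vbetter}
|\delta V_f(\cdot,I)|\le C\sum_\ell\Big(\min\{\ell^{2\alpha},\,r\ell^{\alpha+2\gamma-1}\}+\ell^\alpha r^\gamma\Big)\le Cr^{\gamma'} .
\end{equation}
For the last inequality, note that $\alpha+2\gamma<1$ and split the sum where $\ell^{1+\alpha-2\gamma}=r$.

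\emph{Step 2: the slope and the pressure.} Let $g_r(\xi)$ denote the average of a continuous function $g$ over the square of side $r$ centered at $\xi$. Then $g_r$ is $C^1$, and $r\partial_xg_r$ is the difference of the averages of $g$ over the two vertical sides. Apply Lemma \ref{lem:drift} with $\ell=r$, and use \eqref{Vbetter} and $\gamma'\le2\gamma$. This gives $|\delta\av B_I|\le Cr^{\gamma'}$ when $|I|=r$. Using \eqref{Vbetter} once more,
\begin{equation}\label{weakB}
|\partial_x(f(B))_r|\le C\|f\|_{C^2}\,r^{\gamma'-1}.
\end{equation}
By \eqref{state}, $(\tau,u_2)=G(B,w)$ with $G$ smooth. On the square of side $r$ centered at $\xi$,
\[
G(B,w)=G(B,w(\xi))+D_wG(B(\xi),w(\xi))\,(w-w(\xi))+O(r^{\alpha+\gamma}).
\]
Average the first two laws in \eqref{laws} over this square, and apply \eqref{weakB} to $G(\cdot,w(\xi))$. We find, at every $\xi$ near the origin,
\[
(\partial_sm_r,-\partial_sp_r)=D_wG(B,w)\,\partial_xw_r+O(r^{\gamma'-1}).
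\]
At the origin $D_wG$ is the map $(m,p)\mapsto(p,m)$. So for any $\ve>0$, on a small enough square and for small $r$,
\[
|\partial_xp_r-\partial_sm_r|+|\partial_xm_r+\partial_sp_r|\le\ve|\nabla w_r|+Cr^{\gamma'-1}.
\]
The left side consists of the curl and the divergence of $w_r$. For $1<q<\infty$ and compactly supported $v$, the Calder\'on--Zygmund inequality states that $\|\nabla v\|_{L^q}\le C_q(\|\operatorname{curl}v\|_{L^q}+\|\operatorname{div}v\|_{L^q})$. Apply it to a cutoff of $w_r$, with $\ve$ small in terms of $q$. We obtain $\|\nabla w_r\|_{L^q}\le Cr^{\gamma'-1}$ on a smaller square.

Since $w_{2r}$ is the average of four translates of $w_r$, it follows that $\|w_{2r}-w_r\|_{L^q}\le Cr^{\gamma'}$, and so $\|w-w_r\|_{L^q}\le Cr^{\gamma'}$, near the origin. Hence $\|w(\cdot+\xi)-w\|_{L^q}\le C|\xi|^{\gamma'}$ there. For large $q$ the Besov embedding $B^{\gamma'}_{q,\infty}\subset C^{\gamma'-2/q}$ gives $w\in C^\beta$. Together with \eqref{Vbetter}, this is $(H_\beta)$.
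\end{proof}

\begin{proposition}\label{prop:bern}
If $\alpha>\alpha_*$, then $B=B(s)$ near the origin.
\end{proposition}

\begin{proof}
Decreasing $\alpha$, assume $\alpha_*<\alpha<\frac13$. For $\alpha\le\gamma<\frac{1-\alpha}2$,
\[
\frac{2\alpha}{1+\alpha-2\gamma}-\gamma=\frac{2\gamma^2-(1+\alpha)\gamma+2\alpha}{1+\alpha-2\gamma}\ge2\alpha-\frac{(1+\alpha)^2}8>0,
\]
because the roots of $(1+\alpha)^2=16\alpha$ are $7\pm4\sqrt3$. So $\gamma'-\gamma$ is bounded below by a positive constant. Starting from $(H_\alpha)$, finitely many applications of Lemma \ref{lem:boot} give $(H_\gamma)$ for every $\gamma<\frac{1-\alpha}2$. As $\gamma\uparrow\frac{1-\alpha}2$ we have $\gamma'\to\frac{1+\alpha}2$, so one more application gives $(H_\gamma)$ for some $\gamma>\frac12$.

With this $\gamma$, let $I$ shrink to a point $s$ in Lemma \ref{lem:drift}. Both $\ell^{2\gamma-1}$ and $V_{f_\varpi}$ tend to zero. Therefore $|B(x',s)-B(x,s)|\le C|x-x'|^{2\gamma}$. Since $2\gamma>1$, $B$ does not depend on $x$.
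\end{proof}

\subsection{An elliptic system for the pressure and the flow angle}

We shall use twice the following standard variant of Sard's theorem.

\begin{lemma}\label{lem:sard}
Let $g$ be Lipschitz on a closed rectangle, and let $E$ be a compact subset. If $|\nabla g|\le C\dist(\cdot,E)$ almost everywhere, then $g(E)$ is a null set.
\end{lemma}

\begin{proof}
Divide the rectangle into $n\times n$ congruent pieces. If a piece $R$ meets $E$, then $\max_R\dist(\cdot,E)\le C|R\setminus E|^{1/2}$, so $g$ oscillates on $R$ by at most $Cn^{-1}|R\setminus E|^{1/2}$. By Cauchy--Schwarz, $|g(E)|\le C|\{0<\dist(\cdot,E)\le C/n\}|^{1/2}$, which tends to zero.
\end{proof}

The next proposition holds for every $\alpha>0$. With Proposition \ref{prop:bern}, it proves Theorem \ref{thm:bern}.

\begin{proposition}\label{prop:CR}
If $B=B(s)$, then near the origin $p$ and $\theta$ are $C^{1,\alpha}$ and satisfy \eqref{CR}, and the critical values of $p$ form a null set.
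\end{proposition}

\begin{proof}
Let $\mathcal E(m,\tau)=(1+m^2)/(2\tau)$. Then $D\mathcal E(\nabla h)=(u_2,\,p-B(s))$, and $D^2\mathcal E(0,1)$ is the identity. By the second law in \eqref{laws}, the distribution $\nabla\cdot D\mathcal E(\nabla h)$ is independent of $x$. Thus the difference quotients of $h$ in $x$ are bounded solutions of homogeneous, uniformly elliptic equations in divergence form, with coefficients bounded in $C^\alpha$. The Schauder estimate \cite[Theorem 8.32]{GT} bounds them in $C^{1,\alpha}$. So $m\in C^{1,\alpha}$, and
\begin{equation}\label{pm}
(-p_s,p_x)=\partial_xD\mathcal E(\nabla h)=\mathsf a\nabla m,\qquad \mathsf a:=D^2\mathcal E(\nabla h).
\end{equation}
Hence $p$ and $\theta=\arctan m$ are $C^{1,\alpha}$, in either system of coordinates. At the origin $\mathsf a$ is the identity and the two systems have the same differential, so \eqref{pm} is \eqref{CR} there. Since \eqref{CR} is invariant under our normalizations, it holds at all nearby points too.

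Next, $\nabla\cdot(\mathsf a\nabla m)=0$ and $\partial_x\mathsf a\in C^\alpha$. Taking difference quotients again gives $m_x\in C^{1,\alpha}$, and then $p_x\in C^{1,\alpha}$ by \eqref{pm}. As $\mathsf a$ is close to the identity, \eqref{pm} shows that $|\nabla p|$ is comparable to the Lipschitz function $|m_x|+|p_x|$. Lemma \ref{lem:sard} now applies to $p$ and its critical set.
\end{proof}

\section{Isobars, and rigidity in the periodic channel}\label{sec:channel}

In this section and the next, $(u,p)$ satisfies the hypotheses of Theorem \ref{thm:rigid}, and we return to Cartesian coordinates. Let $\vartheta=0$ on the channel and $\vartheta=\arg z$ on the annulus. The angles $\theta$ and $\vartheta$ may be multivalued, but $\rmd\theta$ is a well-defined closed form on $U$, and $\rmd\vartheta$ is one on $M$.

\subsection{Behavior at the walls}

\begin{lemma}\label{lem:wall}
The functions $p$ and $\theta$ are $C^1$ on $U$ up to the walls. Moreover, $\partial_{\hat n}\psi$ does not take both signs on the same wall.
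\end{lemma}

\begin{proof}
Near a point of $U\cap\partial M$, a continuous branch of $\theta$ agrees on the wall with a smooth function $\theta_0=\vartheta+\text{const}$. In the interior it solves $\nabla\cdot(|u|^2\nabla\theta)=0$, by \eqref{CR}. Test this equation with $\chi^2(\pm(\theta-\theta_0)-\ve)_+$, where $\chi$ is a cutoff, and let $\ve\to0$. This shows that $\theta-\theta_0$ is in $H^1$ near the point, with zero trace. Since the coefficient is $C^\alpha$, the boundary Schauder estimate \cite[Corollary 8.36]{GT} gives $\theta\in C^{1,\alpha}$ up to the wall. By \eqref{CR}, the same holds for $p$.

Let $c$ be the value of $\psi$ on a wall. If $\partial_{\hat n}\psi$ took both signs there, a component of $\{\psi>c\}$ and a component of $\{\psi<c\}$ would both accumulate on that wall. Neither is an island, so each contains a simple non-contractible loop in the interior of $M$. The two loops are disjoint, so one of them separates the other from the wall. It then separates the whole of the other component from the wall, which is a contradiction.
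\end{proof}

\subsection{The winding of the velocity}

The next lemma says that, in the absence of islands, the stagnation set carries no index.

\begin{lemma}\label{lem:index}
If $\eta\in C^1(M)$ is locally constant in a neighborhood of $Z$, then $\int_M\rmd\eta\wedge\rmd(\theta-\vartheta)=0$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $\rmd\eta=0$ on $\{|u|<2\delta\}$. For small $\ve$, choose a smooth Morse function $g$, with distinct critical values and $\|g-\psi\|_{C^1}<\ve$, that is constant on each wall and has no critical points there. To obtain it, mollify $\psi$ after odd reflection at the walls, add a small function of $y$ or $|z|$, and perturb in the interior. The second step removes the critical points on the walls thanks to Lemma \ref{lem:wall}.

Let $\theta_g$ be the angle of $\nabla^\perp g$. On $\{|u|>\delta\}$ the difference $\theta-\theta_g$ has a small single-valued branch, which vanishes on the walls. Also $\theta_g-\vartheta$ is constant on each wall. By Stokes' theorem,
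\begin{equation}\label{indexsum}
\int_M\rmd\eta\wedge\rmd(\theta-\vartheta)=\int_M\rmd\eta\wedge\rmd(\theta_g-\vartheta)=-2\pi\sum_{\nabla g(z)=0}\eta(z)\operatorname{ind}(z),
\end{equation}
where the index is $+1$ at extrema and $-1$ at saddles.

Collapse each component of each level set of $g$ to a point. The resulting Reeb graph is a tree, because every regular level curve in the interior separates $M$. Its leaves are the two walls and the extrema, and the saddles are its vertices of degree three. Consider the path joining the two walls. One binary subtree hangs from each saddle on this path. Counting that saddle, the subtree has as many saddles as extrema. These groups partition the critical points, so it suffices to show that $\eta$ is constant on each group.

Let $D$ be the preimage in $M$ of such a subtree, with its root removed. It is an increasing union of open disks. Its closure lies in the interior of $M$ and contains the whole group, and $g$ equals a constant $c$ on $\partial D$. A component of $\{\psi>c+\ve\}$ or $\{\psi<c-\ve\}$ that met $D$ would lie in $D$, and would be an island. Thus $|g-c|\le2\ve$ on $D$.

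Suppose that $|u(z)|>\delta$ at some $z\in D$. Move from $z$ along a straight line, in the direction $\nabla\psi(z)$ if $g(z)\ge c$ and in the opposite direction otherwise. By uniform continuity of $\nabla\psi$, the quantity $|g-c|$ grows at rate at least $\delta/2$ over a length $\rho>0$ independent of $\ve$. In particular the segment cannot reach $\partial D$. So $\rho\delta/2\le2\ve$, which is false for small $\ve$. Hence $|u|\le\delta$ on the connected set $\overline D$, and $\eta$ is constant there. The sum in \eqref{indexsum} vanishes.
\end{proof}

\begin{proposition}\label{prop:isobar}
For almost every $t$, the isobar $\Gamma_t=\{p=t\}$ is a finite, possibly empty, disjoint union of $C^1$ loops and arcs in $U$, the arcs ending transversally on the walls. If $\Gamma_t$ is oriented by $\nabla^\perp p$, then
\begin{equation}\label{turn}
\frac{\rmd\theta}{\rmd\ell}=\frac{|\nabla p|}{|u|^2}>0\quad\text{along }\Gamma_t,\qquad
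\int_{\Gamma_t}\rmd\theta=\int_{\Gamma_t}\rmd\vartheta .
\end{equation}
\end{proposition}

\begin{proof}
Almost every $t$ lies outside $p(Z)$, by \eqref{P}. Almost every $t$ is also a regular value of $p$ in the interior of $U$, by Proposition \ref{prop:CR}, and of $p$ on $U\cap\partial M$, by Sard's theorem in one variable. This gives the structure of $\Gamma_t$. The first identity is \eqref{CR}. For the second, take $\eta=F(p)$ in Lemma \ref{lem:index}, where $F'\in C_c(\R\setminus p(Z))$ is arbitrary. The coarea formula gives $\int_\R F'(t)\int_{\Gamma_t}\rmd(\theta-\vartheta)\,\rmd t=0$.
\end{proof}

\subsection{The periodic channel}

\begin{proof}[Proof of Theorem \ref{thm:rigid}(a)]
Here $\rmd\vartheta=0$, so \eqref{turn} forces $\Gamma_t$ to be empty for almost every $t$. Hence $p$ is constant. By the vertical momentum equation,
\begin{equation}\label{force}
P:=\int_\T(p+u_2^2)(x,y)\,\rmd x\quad\text{is independent of }y .
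\end{equation}
Since $u_2=0$ on the walls, $u_2$ vanishes identically, and $\psi=\psi(y)$.
\end{proof}

\section{Rigidity in the annulus}\label{sec:annulus}

On the annulus the isobars are not empty, and a priori they may end on the walls. They satisfy the following inequality of isoperimetric type. We write $n=\nabla p/|\nabla p|$.

\begin{lemma}\label{lem:iso}
Let $t$ be as in Proposition \ref{prop:isobar}, with $\Gamma_t$ nonempty. Then
\begin{equation}\label{iso}
\int_{\Gamma_t}\frac{|u|^2}{|\nabla p|}\,\rmd\ell\ \ge\ \int_{\Gamma_t}z\cdot n\,\rmd\ell .
\end{equation}
If equality holds, then $\Gamma_t$ is a non-contractible circle on which $\psi$ and $|u|$ are constant.
\end{lemma}

\begin{proof}
The curve $\Gamma_t$ is oriented as part of the boundary of $\{p<t\}$. Let $a_0$ and $a_1$ be the angular measures of the parts of the inner and outer wall on which $p<t$. Since $\rmd\vartheta$ is closed, \eqref{turn} gives
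\begin{equation}\label{twopi}
\int_{\Gamma_t}\rmd\theta=a_0-a_1\le2\pi .
\end{equation}
By transversality, equality is possible only if $\Gamma_t$ misses the walls.

Parametrize each component of $\Gamma_t$ by $\theta$, denote $\rmd/\rmd\theta$ by a prime, and set $v=ze^{-i\theta}$. By \eqref{turn}, the left side of \eqref{iso} minus the right side equals
\begin{equation}\label{deficit}
\int_{\Gamma_t}\big(|z'|^2-\im(\bar zz')\big)\,\rmd\theta=\int_{\Gamma_t}\big(|v'|^2+\im(\bar vv')\big)\,\rmd\theta .
\end{equation}
On the wall $|z|=r_j$ the velocity is tangential, so $v=\pm ir_j$. By Lemma \ref{lem:wall} the sign is the same at all non-stagnant points of that wall. Also, as many arcs of $\Gamma_t$ start on each wall as end on it. Therefore the images under $v$ of the components of $\Gamma_t$ can be concatenated into closed curves. By \eqref{twopi}, each is parametrized by an interval of length $T\le2\pi$.

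As in Hurwitz's proof of the isoperimetric inequality, expand such a curve in a Fourier series, with coefficients $c_k$ and frequencies $\omega_k=2\pi k/T$. Its contribution to \eqref{deficit} is $T\sum_k(\omega_k^2+\omega_k)|c_k|^2$. This is nonnegative because $|\omega_k|\ge1$ for $k\ne0$, and \eqref{iso} follows.

Suppose that equality holds. Then each closed curve is either constant, or has $T=2\pi$ and only the modes $k=0,-1$. In the first case $|z|$ is constant on the corresponding components, so they cannot meet a wall transversally. In the second case equality holds in \eqref{twopi}. In both cases the components are loops, of the form $z=z_0+c_0e^{i\theta}$. Each is thus a circle along which $\theta$ increases by $2\pi$. By \eqref{twopi} there is only one, and by \eqref{turn} it is non-contractible. The velocity makes a constant angle with this circle and has zero flux through it, so it is tangent to it. Hence $\psi$ is constant on the circle, and so is $|u|$ by Bernoulli's law.
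\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}(b)]
By the divergence theorem, the right side of \eqref{iso} equals
\[
2|\{p<t\}|-\int_{\partial M\cap\{p<t\}}z\cdot\hat n\,\rmd\ell .
\]
Its integral over $t\in(\min p,\max p)$ is therefore
\[
\int_{\partial M}p\,z\cdot\hat n\,\rmd\ell-2\int_Mp=\int_M|u|^2 ,
\]
where the equality is Pohozaev's identity, obtained by testing \eqref{euler} with the vector field $z$. By the coarea formula, the integral of the left side of \eqref{iso} is at most $\int_M|u|^2$. So equality holds in \eqref{iso} for almost every $t$, and the circles given by Lemma \ref{lem:iso} cover almost all of $U$.

Passing to limits, every point of $U$ lies on a non-contractible circle on which $\psi$ and $|u|$ are constant. This circle lies in $U$, so it is a regular level curve of $\psi$. Near it, $|\nabla\psi|$ is a function of $\psi$. Hence the neighboring level curves are equidistant from it, and so concentric with it. The center is thus locally constant on $U$, which proves that $u$ is locally circular.

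These circles and the two walls are nested. So the center $\zeta(\rho)$ is a function of the radius $\rho$, with $|\zeta(\rho)-\zeta(\rho')|\le|\rho-\rho'|$ and $\zeta(r_0)=0$. If $Z$ has zero area, the radii fill a subset of full measure of $[r_0,r_1]$. Then $\zeta$ extends to a Lipschitz function with $\zeta'=0$ almost everywhere. Hence $\zeta\equiv0$ and $u$ is circular.
\end{proof}

\begin{remark}[A laminar flow that is not circular]\label{rem:cantor}
Let $K\subset[r_0,r_1]$ be a Cantor set of positive measure containing the endpoints, and let $\rho_*$ bisect its measure. Put
\[
\zeta(\rho)=\frac12\int_{r_0}^\rho\mathbf 1_K(t)\operatorname{sgn}(\rho_*-t)\,\rmd t .
\]
The circles $|z-\zeta(\rho)|=\rho$ foliate $M$, and they are concentric on each gap of $K$. On the annulus corresponding to the $j$-th gap, place a counterclockwise circular flow with positive speed, vanishing to infinite order at the edges and with $C^j$ norm at most $2^{-j}$. The sum is a $C^\infty$ steady state. Its streamfunction is strictly increasing in $\rho$, so every level set is a non-contractible circle. These circles are not all concentric.
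\end{remark}

\section{Allowing for arbitrary sets of zero velocity}\label{sec:stagnation}

We now prove the last two assertions of Theorem \ref{thm:rigid}. If $u$ is Lipschitz, then
\[
|\nabla p|=|u\cdot\nabla u|\le C\dist(\cdot,Z)
\]
almost everywhere. Lemma \ref{lem:sard}, used in polar coordinates on the annulus, gives \eqref{P}. The other assertion is the following.

\begin{proposition}
On the channel, a $C^\alpha$ steady state without islands is a shear flow if $\alpha>1/2$.
\end{proposition}

\begin{proof}
Normalize $\min p=0$ and let $K=\{p=0\}$. It suffices to show that $P=0$ in \eqref{force}, since then $u_2\equiv0$. Reflect $u_1$ and $p$ evenly, and $u_2$ oddly, across the walls. This gives a $C^\alpha$ weak solution on a torus, because $u_2$ and $u_1u_2$ vanish on the walls.

\emph{Case 1: $u(z_0)\ne0$ for some $z_0\in K$.} On the torus, $\nabla\cdot(|u|^{-2}\nabla p)=0$ in $\{u\neq0\}$, by \eqref{CR}. The strong maximum principle gives $p=0$ on the component containing $z_0$. There $\theta$ is constant, and $|u|$ is constant along streamlines. By continuation, $u=u(z_0)$ and $p=0$ on the whole line $z_0+\R u(z_0)$. This line is horizontal, since $u_2=0$ on the walls. Evaluating \eqref{force} on it gives $P=0$.

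\emph{Case 2: $K\subset Z$.} Then $K=\{B=0\}$. The pressure of a $C^\alpha$ weak solution on a torus is $C^{1,2\alpha-1}$ when $\frac12<\alpha<1$ \cite{Con,CDR}. Since $p$ is minimal on $K$,
\[
p(z)+|u(z)|^2\le C|z-z_0|^{2\alpha}\qquad\text{for }z_0\in K .
\]
Lift everything to the strip $\R\times[y_0,y_1]$, and let $\Theta$ be a primitive of the closed form $(p+u_2^2)\,\rmd x-u_1u_2\,\rmd y$. On a square of side $r$ that meets $K$, the oscillation of $\Theta$ is at most $Cr^{1+2\alpha}=o(r^2)$. So $\Theta(K)$ is a null set, and $\Theta$ is constant on each component of $K$. The function $\Theta-Px/2\pi$ is periodic. Thus $P=0$ as soon as $K$ has an unbounded component.

Suppose instead that $z_0\in K$ lies in a bounded component. Then for small $t>0$ the component $D_t$ of $\{B<t\}$ containing $z_0$ is bounded. Indeed, otherwise for each $R$ a decreasing intersection of continua would join $z_0$ to $\{|z-z_0|=R\}$ within $K$.

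We claim that the image of the map $(\psi,B)$ has zero area. The image of $U$ lies in countably many graphs of continuous functions, by Theorem \ref{thm:bern}. The image of a square of side $r$ that meets $Z$ has area at most $Cr^{1+\alpha}r^\alpha=o(r^2)$. This proves the claim. By Fubini's theorem we may fix a small $t$ for which $\psi(\{B=t\})$ is null.

Let $E$ be the union of $\overline{D_t}$ and the bounded components of its complement in the plane. Then $\partial E$ is connected, and lies in the union of $\{B=t\}$ and the walls. So $\psi(\partial E)$ is connected and null, that is, $\psi$ equals a constant $c$ on $\partial E$. A component of $\{\psi\ne c\}$ that met $E$ would be bounded, and would project to an island. Hence $u=0$ on $D_t$. Then $p$ is constant on $D_t$, so $B=0$ on $\overline{D_t}$. This is impossible, since $B=t$ on the boundary of $D_t$ relative to the strip.
\end{proof}

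\section{Rough laminar states near symmetric flows: Proof of Theorem \ref{thm:flex}}\label{sec:flex}

\subsection{The Airy stress function}
Let $\partial=\frac12(\partial_x-i\partial_y)$. To a pair $(\psi,\phi)$ of real functions on $M$ we associate
\[
W=\partial\psi,\qquad A=\partial^2\phi,\qquad Q=A/W^2,\qquad S=\im(A\overline W^2)=|W|^4\im Q .
\]
The equation $A=W^2$ says that $\nabla^2\phi=\nabla\psi\otimes\nabla\psi+pI$ with $p=\frac12(\Delta\phi-|\nabla\psi|^2)$. In that case $u\otimes u+pI$ is the cofactor matrix of $\nabla^2\phi$, which is divergence free. So our aim is to solve $Q=1$.

Call a function \emph{symmetric} if it depends only on $y$, respectively $|z|$. Where a pair is symmetric, $Q$ is symmetric and real. By approximation, we may assume that the streamfunction $\psi_*$ of $u_*$ is a polynomial in $y$ or $|z|$. Solving $\phi_*''=\psi_*'^2$, respectively $\phi_*''-\phi_*'/|z|=\psi_*'^2$, gives a symmetric real analytic pair with $A_*=W_*^2\neq0$. Below, constants $C$ depend only on $M$ and this pair.

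To avoid any loss of derivatives, we use the Gevrey norms
\[
\|f\|_\mu=\sup_{z\in M}\sum_{j,k\ge0}\frac{|\partial_x^j\partial_y^kf(z)|}{(j!\,k!)^2\mu^{j+k}},\qquad\mu\ge1,
\]
summed over components for vectors and matrices. They decrease with $\mu$ and are finite for real analytic functions.

\begin{lemma}\label{lem:norm}
Each $\|\cdot\|_\mu$ is a Banach algebra norm. For $n\ge1$, $\lambda>0$ and real $\varphi$,
\[
\|f\|_{C^{\alpha}}\le C\mu^{\alpha}\|f\|_\mu,\qquad
\|\nabla f\|_{2^{1/n}\mu}\le Cn^2\mu\|f\|_\mu,\qquad
\|e^{i\lambda\varphi}\|_\mu\le\exp\big(\lambda\mu^{-1}\|\nabla\varphi\|_\mu\big).
\]
\end{lemma}

\begin{proof}
By the Leibniz rule, the sum defining the norm is submultiplicative at each point $z$. The first bound is interpolation. The second follows from $\sup_{k\ge0}(k+1)^22^{-k/n}\le Cn^2$. For the third, fix $z$ and expand $e^{i\lambda(\varphi-\varphi(z))}$ in powers. The sum at $z$ for $\varphi-\varphi(z)$ is at most $\mu^{-1}\|\nabla\varphi\|_\mu$.
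\end{proof}

Write $[\psi,\phi]_\mu=\|\nabla\psi\|_\mu+\|\nabla^2\phi\|_\mu$. A pair is \emph{$\mu$-admissible} if $[\psi-\psi_*,\phi-\phi_*]_\mu\le\eta_0$, where $\eta_0$ is a small constant depending only on $M$ and $(\psi_*,\phi_*)$. For such a pair, $\|A\|_\mu+\|W\|_\mu+\|1/W\|_\mu\le C$ by a Neumann series.

\subsection{Oscillations of the speed}
The first building block brings $\re Q$ closer to $1$, at the price of a small shear stress $S$. From now on, primes label the quantities attached to a perturbed pair.

\begin{lemma}\label{lem:shear}
Let $0<4\delta'\le\delta\le1$, $\lambda\ge4\mu$ and $\sigma=\delta^{1/2}\mu/\lambda$. Let $(\psi,\phi)$ be $\mu$-admissible, with
\[
\|\re Q-1-\delta\|_\mu\le\delta/4,\qquad\|S\|_\mu\le\sigma .
\]
Then there is a pair $(\psi',\phi')$, symmetric in every open band where $(\psi,\phi)$ is, such that
\[
[\psi'-\psi,\phi'-\phi]_\lambda+\lambda\|\psi'-\psi\|_{L^\infty}\le C\delta^{1/2},\qquad
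\|A'-(1+\delta')W'^2\|_\lambda\le C\sigma .
\]
\end{lemma}

\begin{proof}
Define $a>0$ by $(1+\delta')(1+a^2/2)=\re Q$. Then $a^2=\frac{2\delta}{1+\delta'}(1+e)$ with $\|e\|_\mu\le\frac12$, so the binomial series gives $\|a\|_\mu\le C\delta^{1/2}$. Set
\[
\psi'=\psi+\frac a\lambda\sin\lambda\psi,\qquad
\phi'=\phi-\frac{1+\delta'}{\lambda^2}\Big(2a\cos\lambda\psi+\frac{a^2}8\cos2\lambda\psi\Big).
\]
By Lemma \ref{lem:norm}, $\|e^{i\lambda\psi}\|_\lambda\le C$, $\|\nabla^2\psi\|_\lambda\le C\mu$, and $\|\nabla^ka\|_\lambda\le C\delta^{1/2}\mu^k$ for $k\le2$. This gives the first estimate. It also shows that, up to errors of norm at most $C\sigma$,
\[
W'=W(1+a\cos\lambda\psi),\qquad
A'=A+(1+\delta')W^2\Big(2a\cos\lambda\psi+\frac{a^2}2\cos2\lambda\psi\Big).
\]
By the choice of $a$, the last expression equals $(1+\delta')W^2(1+a\cos\lambda\psi)^2+iW^2\im Q$. Since $\|\im Q\|_\mu\le C\sigma$, the second estimate follows.
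\end{proof}

\subsection{Oblique waves}
The second building block changes $S$ by a prescribed amount, very accurately, while raising the frequency only by a logarithmic factor.

\begin{lemma}\label{lem:oblique}
Let $\nu$ be large enough and $\epsilon>0$ small enough, in terms of $M$ and $(\psi_*,\phi_*)$, and let $(\psi,\phi)$ be $\nu$-admissible. Let $c$ and $\chi$ be real functions with
\[
\|c-1\|_\nu\le\tfrac14,\qquad\|\chi\|_\nu\le2,\qquad\|\nabla\chi\|_\nu+\|\nabla^2\chi\|_\nu\le L,
\]
where $1\le L\le\nu$, and put $\nu'=\nu\log^4\nu$. For either sign there is a pair $(\psi',\phi')$, equal to $(\psi,\phi)$ outside the support of $\chi$, such that
\[
[\psi'-\psi,\phi'-\phi]_{\nu'}+\nu\|\psi'-\psi\|_{L^\infty}\le C\epsilon,\qquad
\|S'-S\mp\epsilon^2\chi^2c\|_{\nu'}\le C\epsilon L/\nu .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the ansatz.} Let $N=\lceil\log_2\nu\rceil$ and $\Lambda=\lceil N^3\nu\rceil$. Let $\varphi$ be one of the two phases $x+y$, $x-y$ on the channel, or one of $\arg z+\log|z|$, $\arg z-\log|z|$ on the annulus. Then $e^{i\Lambda\varphi}$ and $\zeta=\partial\varphi$ are single-valued. We take
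\begin{equation}\label{ansatz}
\psi'=\psi+\frac{\epsilon\chi}\Lambda\,a(z)\sin\Lambda\varphi,\qquad
\phi'=\phi+\frac{\epsilon\chi}{\Lambda^2}\,f(z,\Lambda\varphi),
\end{equation}
where $a$ and $f$ are real, and $f(z,t)$ is $2\pi$-periodic in $t$ with mean $\av f=0$. For functions $f=\sum_jf_j(z)e^{ijt}$ we use the algebra norm $\|f\|_\mu=\sum_je^{|j|}\|f_j\|_\mu$. The mean is bounded in this norm, and so is $\partial_t^{-1}$ on functions of zero mean.

Put $\mathcal D=\zeta\partial_t+\Lambda^{-1}\partial$, $g=\mathcal D(a\sin t)$ and $k=\mathcal D^2f$. Apart from terms in which $\chi$ is differentiated, $W'=W+\epsilon\chi g$ and $A'=A+\epsilon\chi k$, evaluated at $t=\Lambda\varphi$. Apart from the same terms, $S'-S=\epsilon\chi\mathcal L+\epsilon^2\chi^2\mathcal N$, where
\[
\mathcal L=\im\big(k\overline W^2+2A\overline W\bar g\big),\qquad
\mathcal N=\im\big(2k\overline W\bar g+A\bar g^2+\epsilon\chi k\bar g^2\big).
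\]
Note that $\av{\mathcal L}=0$. We shall solve approximately
\begin{equation}\label{cell}
\mathcal L+\epsilon\chi\big(\mathcal N-\av{\mathcal N}\big)=0,\qquad\av{\mathcal N}=\pm c .
\end{equation}

\emph{Step 2: the leading terms.} Define
\[
\beta=-\frac{2\im(A\overline W\bar\zeta)}{\im(\zeta^2\overline W^2)},\qquad
\omega_1=2|\zeta|^2\im(\zeta\overline W),\qquad
\omega=\frac12\big(\beta\omega_1+\im(A\bar\zeta^2)\big).
\]
For the base pair, $\zeta\overline{W_*}=\rho e^{i\varkappa}$, where $\rho>0$ is analytic and $\varkappa$ is an odd multiple of $\pi/4$. The two phases give opposite values of $\sin2\varkappa=\tan\varkappa\in\{1,-1\}$. Using $A_*=W_*^2$, we compute
\[
\im(\zeta^2\overline{W_*}^2)=\rho^2\sin2\varkappa,\qquad
\omega_*=\rho^2\big(\tan\varkappa-\tfrac12\sin2\varkappa\big)=\tfrac12\rho^2\sin2\varkappa .
\]
Choose the phase so that $\omega_*$ has the sign $\pm$ of \eqref{cell}. If $\eta_0$ is small, admissibility implies that $1/\im(\zeta^2\overline W^2)$, $\beta$ and $\omega_1$ are bounded in $\|\cdot\|_\nu$, and that $\|\omega_*/\omega-1\|_\nu\le\frac1{10}$.

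Write $\partial_t^2f=\beta a\cos t+H$ with $\av H=0$, and regard $(a,H)$ as the unknown. The parts of $g$ and $k$ that contain no $\Lambda^{-1}\partial$ are $\zeta a\cos t$ and $\zeta^2(\beta a\cos t+H)$. Substituting,
\begin{equation}\label{split}
\begin{aligned}
\mathcal L+\epsilon\chi\big(\mathcal N-\av{\mathcal N}\big)&=\im(\zeta^2\overline W^2)\,\big(H-R_1(a,H)\big),\\
\av{\mathcal N}&=\omega a^2+\omega_1a\av{H\cos t}+R_2(a,H).
\end{aligned}
\end{equation}
The remainders are real, $\av{R_1}=0$, and $R_2$ is independent of $t$. They are polynomials of degree at most three in $a$, $H$, $\partial_t^{-1}H$, $\partial_t^{-2}H$ and their spatial derivatives of order at most two. Each spatial derivative, whether of an unknown or of a coefficient, comes with a factor $\Lambda^{-1}$. Each monomial contains such a derivative or a factor $\epsilon$.

\emph{Step 3: the iteration.} Let $\nu_n=2^{n/N}\nu$ for $0\le n\le N+1$, so that $\nu_n\le4\nu$. Let $C_0=2\||\omega_*|^{-1/2}\|_1$, and let $\mathcal B_n$ be the set of $(a,H)$ with $\|a\|_{\nu_n}\le C_0$ and $\|H\|_{\nu_n}\le1$. By Lemma \ref{lem:norm}, an operator $\Lambda^{-1}\nabla$ costs a factor $CN^2\nu/\Lambda\le C/N$ when the index of the norm is multiplied by $2^{1/(2N)}$. So, as maps from $\mathcal B_n$ to the norm $\|\cdot\|_{\nu_{n+1}}$, the remainders $R_1$ and $R_2$ are bounded by $C\kappa$ and have Lipschitz constant $C\kappa$, where $\kappa=\epsilon+1/N$.

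Starting from $a_0=H_0=0$, define $H_{n+1}$ and $a_{n+1}>0$ by
\[
H_{n+1}=R_1(a_n,H_n),\qquad
\omega a_{n+1}^2=\pm c-\omega_1a_n\av{H_{n+1}\cos t}-R_2(a_n,H_n).
\]
If $(a_n,H_n)\in\mathcal B_n$ and $\kappa$ is small, then $|\omega_*|a_{n+1}^2$ lies within $\frac12$ of $1$ in $\|\cdot\|_{\nu_{n+1}}$. On that ball the square root is Lipschitz and bounded by $2$. Thus $(a_{n+1},H_{n+1})\in\mathcal B_{n+1}$, and the iteration map has Lipschitz constant $C\kappa\le\frac12$. It follows that
\[
\|a_{N+1}-a_N\|_{4\nu}+\|H_{N+1}-H_N\|_{4\nu}\le C2^{-N}\le C/\nu .
\]
By \eqref{split}, $(a,H)=(a_N,H_N)$ solves \eqref{cell} up to errors at most $C/\nu$ in $\|\cdot\|_{4\nu}$.

\emph{Step 4: conclusion.} For large $\nu$ we have $\nu'\ge\max\{4\nu,\Lambda\|\nabla\varphi\|_1\}$, so $\|e^{i\Lambda\varphi}\|_{\nu'}\le e$. Hence the substitution $t=\Lambda\varphi$ has norm at most one from $\|\cdot\|_{4\nu}$ to $\|\cdot\|_{\nu'}$. The terms of $\nabla\psi'$ and $\nabla^2\phi'$ in which $\chi$ is differentiated have norm at most $C\epsilon L/\Lambda$. Both estimates now follow from \eqref{ansatz} and \eqref{cell}.
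\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
\emph{Step 1: parameters.} Let $\alpha=\alpha_*$ and $b=1+\sqrt3/2$, so that $4\alpha=b^{-2}$ and $1+\alpha=2/b$. For large $q$ set
\[
\log\lambda_q=b^q-(3/2)^q,\qquad
\delta_q=4^{-q}\lambda_q^{-2\alpha},\qquad
\mu_q=\lambda_{q-1}\log^9\lambda_{q-1},\qquad
\sigma_q=\delta_q^{1/2}\mu_q/\lambda_q .
\]
Then $4\delta_{q+1}\le\delta_q$ and $4\mu_q\le\lambda_q$. Since $(1+\alpha)r-1-4\alpha r^2=-(1-r/b)^2$ for all $r$,
\begin{align*}
\log\frac{\delta_{q+1}^2}{\sigma_q}
&=(1+\alpha)\log\lambda_q-\log\lambda_{q-1}-4\alpha\log\lambda_{q+1}+O(q)\\
&=\Big(1-\frac3{2b}\Big)^2\Big(\frac32\Big)^{q-1}+O(q).
\end{align*}
Also $\log\sigma_q=-b^{q-1}+o(b^q)$. Consequently
\begin{equation}\label{params}
\frac{\sigma_q^{1/2}}{\delta_{q+1}}\to0,\qquad
\frac{4^q\sigma_q^{1/2}}{\lambda_q\sigma_{q+1}}\to0\qquad\text{as }q\to\infty .
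\end{equation}

Let $d$ be the distance to $\partial M$, rescaled so that $\max d=2$, and let $M_q=\{d\ge1+2^{-q}\}$. Fix a function $\chi_0:\R\to[0,1]$ of Gevrey class $2$ that equals $0$ on $(-\infty,\frac12]$ and $1$ on $[1,\infty)$. For $q\ge1$ put $\chi_q=\chi_0(2^q(d-1))$. It equals $1$ on $M_q$ and is supported in $M_{q+1}$, and its derivatives of order $n$ are bounded by $(C2^q)^n(n!)^2$. So for large $q$ and $\nu\ge\lambda_q$, it satisfies the hypotheses of Lemma \ref{lem:oblique} with $L=C4^q$.

\emph{Step 2: the induction.} For $q\ge q_0$, with $q_0$ large, we construct $\mu_q$-admissible pairs $(\psi_q,\phi_q)$, symmetric outside $M_q$, such that
\begin{equation}\label{induct}
\|\re Q_q-1-\delta_q\|_{\mu_q}\le\delta_q/4,\qquad\|S_q\|_{\mu_q}\le\sigma_q .
\end{equation}
Let $\xi=\chi_1\cos x$ on the channel and $\xi=\chi_1\cos(\arg z)$ on the annulus. We start from
\[
\psi_{q_0}=\psi_*+\tau_0\,\xi,\qquad\phi_{q_0}=(1+\delta_{q_0})\phi_*,\qquad\tau_0=\sigma_{q_0}\mu_{q_0}^{-1/2}.
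\]
Then $\|Q_{q_0}-1-\delta_{q_0}\|_{\mu_{q_0}}\le C\tau_0$, which implies \eqref{induct}.

Given $(\psi_q,\phi_q)$, apply Lemma \ref{lem:shear} with $(\delta,\delta',\mu,\lambda)=(\delta_q,\delta_{q+1},\mu_q,\lambda_q)$. The new pair satisfies $\|S'\|_{\lambda_q}\le C_1\sigma_q$ for a constant $C_1$. It is symmetric outside $M_q$, so $S'$ vanishes there and $S'=\chi_q^2S'$. Put $\epsilon^2=4C_1\sigma_q$, and apply Lemma \ref{lem:oblique} twice with $\chi=\chi_q$:
\begin{itemize}
\item first with $\nu=\lambda_q$, the sign $+$ and $c=1-S'/\epsilon^2$, which replaces $S'$ by $\epsilon^2\chi_q^2$ up to the stated error;
\item then with $\nu=\lambda_q\log^4\lambda_q$, the sign $-$ and $c=1$, which removes $\epsilon^2\chi_q^2$.
\end{itemize}
Call the result $(\psi_{q+1},\phi_{q+1})$. It is symmetric outside $M_{q+1}$. The final index $\nu'$ is at most $\mu_{q+1}$, and
\[
\|Q_{q+1}-1-\delta_{q+1}\|_{\mu_{q+1}}\le C\sigma_q^{1/2},\qquad
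\|S_{q+1}\|_{\mu_{q+1}}\le C4^q\sigma_q^{1/2}/\lambda_q .
\]
By \eqref{params}, this gives \eqref{induct} for $q+1$. Every pair that occurs is admissible. Indeed, the norms decrease with their index, and the increments add up to at most $C\sum_{q\ge q_0}\delta_q^{1/2}$, which is less than $\eta_0$ for large $q_0$.

\emph{Step 3: the limit.} By Lemma \ref{lem:norm} and \eqref{params},
\[
\|\nabla(\psi_{q+1}-\psi_q)\|_{C^{\alpha}}+\|\nabla^2(\phi_{q+1}-\phi_q)\|_{C^{\alpha}}
\le C\delta_q^{1/2}\lambda_q^\alpha+C\sigma_q^{1/2}\mu_{q+1}^\alpha\le C2^{-q}.
\]
Also $\|\psi_{q+1}-\psi_q\|_{L^\infty}\le C\delta_q^{1/2}/\lambda_q$. So $\psi_q$ converges in $C^{1,\alpha}$ to some $\psi$, and $\nabla^2\phi_q$ converges in $C^\alpha$. By \eqref{induct}, the limits satisfy $A=W^2$. The function $\psi$ is symmetric near the walls, hence constant on each of them. Therefore $u=\nabla^\perp\psi$ is the velocity of a $C^{\alpha_*}$ steady state, and $\|u-u_*\|_{C^{\alpha_*}}\le C2^{-q_0}$.

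For large $q_0$ the derivative of $\psi$ in $y$, respectively $|z|$, never vanishes. So $u$ has no stagnation points, and each level set of $\psi$ is a graph over the periodic variable. Finally,
\[
\|\psi-\psi_{q_0}\|_{L^\infty}\le C\delta_{q_0}^{1/2}/\lambda_{q_0}=C\mu_{q_0}^{-1/2}\tau_0,
\]
while $\psi_{q_0}$ oscillates by $2\tau_0$ on the middle curve $\{d=2\}$. For large $q_0$, therefore, $\psi$ is not symmetric.
\end{proof}

We close with two remarks on the scope of the results.

\begin{remark}[Failure of Bernoulli's law]\label{rem:bern}
Sections \ref{sec:channel} and \ref{sec:annulus} use the hypothesis $\alpha>\alpha_*$ only through Proposition \ref{prop:bern}. So parts (a) and (b) of Theorem \ref{thm:rigid} hold for every $\alpha>0$ if $B$ is constant along streamlines in $U$. It follows that $B$ is not constant along all streamlines of the flows in Theorem \ref{thm:flex}. Hence Theorem \ref{thm:bern} is false for $\alpha\le\alpha_*$.
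\end{remark}

\begin{remark}[The role of \eqref{P}]
We have not been able to remove \eqref{P} when $\alpha_*<\alpha\le\frac12$ on the channel, or when $\alpha_*<\alpha<1$ on the annulus. It plays no part in the sharpness of $\alpha_*$, because the flows of Theorem \ref{thm:flex} have no stagnation points.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BT} C.~Bardos and E.~S. Titi. $C^{0,\alpha}$ boundary regularity for the pressure in weak solutions of the 2d Euler equations. \emph{Philos. Trans. Roy. Soc. A}, 380, 2022.

\bibitem{CFZ} D.~Cao, B.~Fan, and W.~Zhan. Rigidity of steady ideal flows with shear boundary conditions. arXiv:2612.03759, 2026.

\bibitem{CS} A.~Choffrut and L.~Sz\'ekelyhidi, Jr. Weak solutions to the stationary incompressible Euler equations. \emph{SIAM J. Math. Anal.}, 46:4060--4074, 2014.

\bibitem{CDR} M.~Colombo and L.~De~Rosa. Regularity in time of H\"older solutions of Euler and hypodissipative Navier--Stokes equations. \emph{SIAM J. Math. Anal.}, 52:221--238, 2020.

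\bibitem{Con} P.~Constantin. Local formulae for the hydrodynamic pressure and applications. \emph{Russian Math. Surveys}, 69:395--418, 2014.

\bibitem{CET} P.~Constantin, W.~E, and E.~S. Titi. Onsager's conjecture on the energy conservation for solutions of Euler's equation. \emph{Comm. Math. Phys.}, 165:207--209, 1994.

\bibitem{DLS} C.~De~Lellis and L.~Sz\'ekelyhidi, Jr. Dissipative continuous Euler flows. \emph{Invent. Math.}, 193:377--407, 2013.

\bibitem{DN} T.~D. Drivas and M.~Nualart. A geometric characterization of steady laminar flow. arXiv:2410.18946, 2024.

\bibitem{EPP} A.~Enciso, J.~Pe\~nafiel-Tom\'as, and D.~Peralta-Salas. Steady 3d Euler flows via a topology-preserving convex integration scheme. arXiv:2501.13632, 2025.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, second edition, 1983.

\bibitem{GR} V.~Giri and R.-O. Radu. The Onsager conjecture in 2D: a Newton--Nash iteration. \emph{Invent. Math.}, 238:691--768, 2024.

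\bibitem{GLXX} C.~Gui, Q.~Li, C.~Xie, and H.~Xu. Pressure estimates and classifications for steady $H^1_{\rm loc}$-solutions to two-dimensional incompressible Euler equations. arXiv:2609.32647, 2026.

\bibitem{GXX24} C.~Gui, C.~Xie, and H.~Xu. On a classification of steady solutions to two-dimensional Euler equations. arXiv preprint, 2024.

\bibitem{GXX26} C.~Gui, C.~Xie, and H.~Xu. A selection principle for 2D steady Euler flows via the vanishing viscosity limit. arXiv:2601.08647, 2026.

\bibitem{HN17} F.~Hamel and N.~Nadirashvili. Shear flows of an ideal fluid and elliptic equations in unbounded domains. \emph{Comm. Pure Appl. Math.}, 70:590--608, 2017.

\bibitem{HN19} F.~Hamel and N.~Nadirashvili. A Liouville theorem for the Euler equations in the plane. \emph{Arch. Ration. Mech. Anal.}, 233:599--642, 2019.

\bibitem{HN23} F.~Hamel and N.~Nadirashvili. Circular flows for the Euler equations in two-dimensional annular domains, and related free boundary problems. \emph{J. Eur. Math. Soc.}, 25:323--368, 2023.

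\bibitem{Isett} P.~Isett. A proof of Onsager's conjecture. \emph{Ann. of Math.}, 188:871--963, 2018.

\bibitem{Kallen} A.~K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.}, 16:29--50, 1978.

\bibitem{Lions} P.-L. Lions. Two geometrical properties of solutions of semilinear problems. \emph{Applicable Anal.}, 12:267--272, 1981.

\bibitem{Nad} N.~Nadirashvili. On stationary solutions of two-dimensional Euler equation. \emph{Arch. Ration. Mech. Anal.}, 209:729--745, 2013.

\bibitem{Nash} J.~Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.}, 60:383--396, 1954.

\bibitem{Tione} R.~Tione. Rigidity of shear flows of the Euler equations in the plane. arXiv:2603.03153, 2026.

\bibitem{WZ} Y.~Wang and W.~Zhan. On the rigidity of the 2D incompressible Euler equations. arXiv:2307.00197, 2023.

\bibitem{Young} L.~C. Young. An inequality of the H\"older type, connected with Stieltjes integration. \emph{Acta Math.}, 67:251--282, 1936.

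\end{thebibliography}

\end{document}
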